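\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\DI}{\mathsf{DI}}
\newcommand{\IND}{\mathsf{IND}}
\newcommand{\SQR}{\mathsf{SQR}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}

\title{From dispersers and shattering to simulation theorems with smaller gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kozachinskiy constructed gadgets with $k$ input bits per player that admit a deterministic query-to-communication simulation theorem for outer functions of arity about $2^{k/2}$. He also showed that hitting distributions cannot give more. We go past this trade-off in two ways.

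First, we prove a simulation theorem for every two-source disperser, with no use of hitting distributions. This raises the arity to $\Omega(2^k/k)$, and to $2^k/k^{O(1)}$ for an explicit gadget.

Second, we prove a simulation theorem for a gadget of \emph{sublogarithmic} communication complexity. The gadget is the XOR of two Indexing Functions pointing in opposite directions. With communication complexity $O(\sqrt{\log n})$ it gives a bound that is tight, up to a constant factor, for all outer functions and relations of arity $n$. To our knowledge, all earlier theorems of this generality needed a gadget of communication complexity $\Omega(\log n)$. The main tool is an online version of the Sauer--Shelah--Pajor lemma.
\end{abstract}

\section{Introduction}

Let $f$ be a Boolean function on $\{0,1\}^n$ or, more generally, a relation $f\subset\{0,1\}^n\times\mathcal O$. Let $g:A\times B\to\{0,1\}$ be a \emph{gadget}. In the problem $f\circ g$, Alice holds $a\in A^n$, Bob holds $b\in B^n$, and they must solve $f$ on the string $(g(a_1,b_1),\ldots,g(a_n,b_n))$. By running a decision tree for $f$ they achieve
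$$D^{cc}(f\circ g)\le D^{dt}(f)\cdot D^{cc}(g),$$
where $D^{dt}$ and $D^{cc}$ denote deterministic query and communication complexity. A \emph{simulation theorem}, or lifting theorem, gives a comparable lower bound for all $f$ of a given arity $n$.

How small can the gadget be in terms of $n$? There are two natural measures of its size. One is the number $k$ of input bits per player. The other is $D^{cc}(g)\le k+1$, which is the factor by which composition inflates the complexity of $f$.

The first simulation theorems, by Raz and McKenzie \cite{RM} and by G\"o\"os, Pitassi and Watson \cite{GPW}, used the Indexing Function $\IND_m(p,y)=y_p$, where $p\in[m]$, $y\in\{0,1\}^m$ and $m$ is polynomial in $n$. Chattopadhyay et al.\ \cite{CKLM} and Wu et al.\ \cite{WYY} obtained $k=O(\log n)$ with Inner Product. The proof in \cite{CKLM} applies to any gadget that has, for each of the two colors, an \emph{$h$-hitting distribution}. This is a random rectangle of that color which meets, with probability at least $0.9$, any fixed rectangle whose sides have density at least $2^{-h}$. The admissible arity is then about $2^h$, and Inner Product has $h\approx k/2$. Kozachinskiy built hitting distributions from expanders and proved the following.

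\begin{theorem}[\cite{Koz}]\label{thm:old}
For every large enough odd prime power $q$ there is an explicit gadget $\SQR^q$ with $k=2\log q$ bits per player such that, for all $n\le 2^{k/2-200}$ and all $f:\{0,1\}^n\to\{0,1\}$,
$$D^{cc}(f\circ\SQR^q)\ge\frac{k/2-\log n-200}{4}\cdot D^{dt}(f).$$
\end{theorem}

The same paper identifies two obstacles to further progress. Every gadget has $h\le k/2+O(1)$, and the factor $n$ lost in the Thickness Lemma of \cite{RM} is unavoidable.

Later work enlarged the class of usable gadgets. Chattopadhyay et al.\ \cite{CFKMP} treated gadgets of exponentially small discrepancy. Manor and Meir \cite{MM} treated all gadgets of discrepancy at most $n^{-c}$, for a large constant $c$. Lovett et al.\ \cite{LMMPZ} reduced the size of the Indexing Function to $m=O(n\log n)$, and also gave a version in which $m$ is polynomial in $D^{dt}(f)$ and $\log n$. Constant-size gadgets are known to work for other complexity measures or for special outer functions; see \cite{Iyer,Pab} for recent examples.

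As far as we know, $2^{k/2}$ has remained the best arity for $k$ bits per player, and every simulation theorem covering all outer relations has had $D^{cc}(g)=\Omega(\log n)$. Getting below the logarithm is a well-known problem, discussed in \cite{BK,LMMPZ,MM}. Beame and Koroth \cite{BK} show that the usual entropy invariants do not suffice for Inner Product on significantly fewer than $\log n$ bits.

\subsection{Our results}

Our first result replaces hitting distributions by a weaker property. Call a (possibly partial) gadget $g:A\times B\to\{0,1\}$ a \emph{$\tau$-disperser} if it takes both values $0$ and $1$ on every rectangle $X\times Y$ with $|X|\ge\tau|A|$ and $|Y|\ge\tau|B|$.

\begin{theorem}\label{thm:disp}
If $g$ is a $\tau$-disperser, then for every relation $f$ of arity $n$,
$$D^{cc}(f\circ g)\ge\frac12\log\Big(\frac1{64\tau n}\Big)\cdot D^{dt}(f).$$
\end{theorem}

A gadget with $h$-hitting distributions of both colors is a $2^{-h}$-disperser. A gadget of discrepancy $\delta$ under the uniform distribution is a $2\sqrt\delta$-disperser. So, up to constants, Theorem \ref{thm:disp} contains Theorem \ref{thm:old} and the deterministic theorems of \cite{CKLM,CFKMP,MM}. But dispersers exist with $\tau$ far below $2^{-k/2}$, and this doubles the exponent in Theorem \ref{thm:old}.

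\begin{corollary}\label{cor:ramsey}
For all large enough $k$ there is $g:\{0,1\}^k\times\{0,1\}^k\to\{0,1\}$ such that, for all $n$ and all relations $f$ of arity $n$,
$$D^{cc}(f\circ g)\ge\frac{k-\log n-\log k-7}{2}\cdot D^{dt}(f).$$
With $O(\log k)$ in place of $\log k+7$, this holds for a gadget computable in time $k^{O(1)}$.
\end{corollary}

Theorem \ref{thm:disp} still relies on the Thickness Lemma, and it still needs a gadget of at least logarithmic communication complexity. Our main result removes both. Define the \emph{Double Index} gadget $\DI_m$ as follows. Each player holds a \emph{pointer} from $[m]$ and a \emph{table} from $\{0,1\}^m$, and each pointer selects a bit of the other player's table:
$$\DI_m\big((p,x),(q,y)\big)=y_p\oplus x_q.$$
It contains $\IND_m$, and the players can compute it by exchanging the pointers and the two selected bits. Hence $\log m\le D^{cc}(\DI_m)\le2\lceil\log m\rceil+2$.

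\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma$ such that the following holds for all $n,m\ge2$. If $f$ is a relation of arity $n$ and $D=D^{dt}(f)\ge1$, then
$$D^{cc}(f\circ\DI_m)\ge D\cdot\Big(\log m-\gamma\sqrt{\log D}-\gamma\log\log(nm)\Big).$$
\end{theorem}

Since $D\le n$, we obtain a tight bound in the following range.

\begin{corollary}\label{cor:main}
There is an absolute constant $\gamma'$ such that, whenever $n\ge2$ and $\log m\ge\gamma'\sqrt{\log n}$, every relation $f$ of arity $n$ satisfies
$$D^{cc}(f\circ\DI_m)=\Theta\big(D^{dt}(f)\cdot\log m\big)=\Theta\big(D^{dt}(f)\cdot D^{cc}(\DI_m)\big).$$
\end{corollary}

Thus a gadget of communication complexity $\ell$ can serve all outer relations of arity $2^{\Omega(\ell^2)}$, where the previous bound was $2^{O(\ell)}$. The table compares gadgets for which $D^{cc}(f\circ g)=\Theta(D^{dt}(f)\cdot D^{cc}(g))$ holds for all $f$ of arity $n$. Here $\varepsilon>0$ is any constant.

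\begin{center}
\begin{tabular}{l|ccc}
 & Alice's bits & Bob's bits & $D^{cc}(g)$\\ \hline
\cite{CKLM,Koz} & $(2+\varepsilon)\log n$ & $(2+\varepsilon)\log n$ & $\Theta(\log n)$\\
\cite{LMMPZ} & $(1+\varepsilon)\log n$ & $n^{1+\varepsilon}$ & $\Theta(\log n)$\\
Corollary \ref{cor:ramsey} & $(1+\varepsilon)\log n$ & $(1+\varepsilon)\log n$ & $\Theta(\log n)$\\
Corollary \ref{cor:main} & $2^{O(\sqrt{\log n})}$ & $2^{O(\sqrt{\log n})}$ & $\Theta(\sqrt{\log n})$
\end{tabular}
\end{center}

One would most like a single constant-size gadget that works for every arity. We neither prove nor refute that such a gadget exists. The inputs of $\DI_m$ are also long, so Theorem \ref{thm:main} gives neither inputs of $o(\log n)$ bits nor an Indexing gadget with $m=o(n)$.

\medskip
Let us describe the proofs. Theorem \ref{thm:disp} follows the simulation of \cite{RM,GPW,CKLM} with one change. At a query, only one player projects the current set of inputs, while the other fixes a single value.

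Theorem \ref{thm:main} needs a different argument. Once the pointers are fixed, either player can set the value of a copy of $\DI_m$ by changing one table bit. As the protocol runs, the players lose control over some bits of their tables. Our online shattering lemma says that a player can keep \emph{joint} control over a random set of positions, while giving up few of them over the whole run. We choose the pointers at random inside these sets. A variable of $f$ is queried in two situations: when a pointer becomes predictable, and when a player gives up the very bit that is pointed at. In both situations the other player can still enforce the answer. The protocol pays for queries of the first kind. Queries of the second kind are rare, because the pointers of the two players stay almost independent.

Several ingredients have precedents. Chan et al.\ \cite{CLRS} restrict a gadget at random after the computation is fixed. Garg et al.\ \cite{GGKS} discard all small exceptional sets in advance. G\"o\"os et al.\ \cite{GRSS} use the fact that a dense subset of the cube shatters most of a sparse random set. Our rebuilding on several time scales resembles the dynamization method of Bentley and Saxe \cite{BS}.

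\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes notation and recalls three known lemmas. Theorem \ref{thm:disp} and Corollary \ref{cor:ramsey} are proved in Section \ref{sec:disp}. Section \ref{sec:online} contains the online shattering lemma, and Section \ref{sec:main} deduces Theorem \ref{thm:main} from it. The last two sections do not depend on Section \ref{sec:disp}.

\section{Preliminaries}\label{sec:prelim}

\hspace{\parindent}\textbf{Sets.} We write $[n]=\{1,\ldots,n\}$, and $\log$ is to base 2. For $X\subset A^F$, let $\dens(X)=|X|/|A|^{|F|}$, and let $X_S$ be the projection of $X$ onto $S\subset F$. A \emph{$\rho$-random subset} of a finite set $U$ includes each element independently with probability $\rho$. Its distribution is denoted by $\mu_\rho$.

\medskip
\textbf{Communication and query complexity.} We assume that a relation $f\subset\{0,1\}^n\times\mathcal O$ allows at least one output on every input. Total and partial functions are special cases. If $g$ is partial, a protocol for $f\circ g$ has to be correct only when all $n$ copies of $g$ are defined.

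Let $D=D^{dt}(f)$. An \emph{adversary} for $f$ is a deterministic rule for answering queries to an input $z\in\{0,1\}^n$ with the following property. After fewer than $D$ queries, no output is correct for all $z$ consistent with the answers. An adversary exists, because each query has an answer that lowers the query complexity of the restricted relation by at most one.

\medskip
\textbf{Thickness.} Let $X\subset A^F$ be non-empty and let $i\in F$. Each $x'\in X_{F\setminus\{i\}}$ defines an \emph{$i$-fiber} of $X$, namely the set of all $a\in A$ that extend $x'$ to an element of $X$. The average size of an $i$-fiber is $AvgDeg_i(X)=|X|/|X_{F\setminus\{i\}}|$.

\begin{lemma}[Thickness Lemma, \cite{RM}]\label{lem:thick}
Suppose that $|F|\le n$ and $AvgDeg_i(X)\ge d$ for all $i\in F$. Then $X$ has a subset of size at least $|X|/2$ all of whose fibers have size at least $d/(2n)$.
\end{lemma}

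\textbf{Shattering.} A set $Y\subset\{0,1\}^U$ \emph{shatters} $W\subset U$ if $Y_W=\{0,1\}^W$.

\begin{lemma}[\cite{Pajor}]\label{lem:pajor}
A uniformly random $W\subset U$ is shattered by $Y$ with probability at least $\dens(Y)$.
\end{lemma}

\textbf{Down-sets.} A family $\mathcal G$ of subsets of $U$ is a \emph{down-set} if it is closed under taking subsets. In this case $\mu_\rho(\mathcal G)$ is non-increasing in $\rho$. Let $\dist(V,\mathcal G)$ be the least number of elements whose removal puts $V$ into $\mathcal G$. We use a form of Talagrand's inequality for two product measures.

\begin{lemma}[cf.\ \cite{Tal}]\label{lem:tal}
If $\mathcal G$ is a non-empty down-set, $0<\rho<1/2$, and $V$ is $\rho$-random, then $\E\,2^{\dist(V,\mathcal G)}\le1/\mu_{2\rho}(\mathcal G)$.
\end{lemma}

For completeness, Lemmas \ref{lem:thick}--\ref{lem:tal} are proved in the Appendix.

\medskip
\textbf{Information.} We use the standard properties of entropy $H$ and mutual information $I$. In any base of the logarithm, an event of probability $\pi$ has entropy at most $\pi\log(e/\pi)$.

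\section{Simulation from Dispersers}\label{sec:disp}

Fix a $\tau$-disperser $g:A\times B\to\{0,1\}$. We may assume $64\tau n<1$, as otherwise Theorem \ref{thm:disp} is trivial. Call a non-empty $X\subset A^F$ \emph{thick} if all its fibers have size at least $4\tau|A|$. Thick subsets of $B^F$ are defined in the same way, with $4\tau|B|$.

\begin{lemma}\label{lem:step}
Let $X\subset A^F$ and $Y\subset B^F$ be thick, let $i\in F$, and let $\beta\in\{0,1\}$. There is $a\in A$ such that the sets
$$X'=\{x_{F\setminus\{i\}}:x\in X,\ x_i=a\},\qquad Y'=\{y_{F\setminus\{i\}}:y\in Y,\ g(a,y_i)=\beta\}$$
are thick and satisfy $\dens(X')\ge\dens(X)/2$ and $\dens(Y')\ge\dens(Y_{F\setminus\{i\}})/2$. The same holds with the players interchanged.
\end{lemma}

\begin{proof}
Let $a=x_i$ for a uniformly random $x\in X$. Given the other coordinates, $a$ is uniform on a fiber. So it takes each value with probability at most $1/(4\tau|A|)$.

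Fix an $i$-fiber $L$ of $Y$. Since $|L|\ge\tau|B|$, fewer than $\tau|A|$ values of $a$ have no $b\in L$ with $g(a,b)=\beta$. Hence each element of $Y_{F\setminus\{i\}}$ is missing from $Y'$ with probability less than $1/4$. By Markov's inequality, the bound on $\dens(Y')$ fails with probability less than $1/2$.

The bound on $\dens(X')$ fails exactly for the values of $a$ that have probability less than $1/(2|A|)$. Their total probability is less than $1/2$. So some $a$ satisfies both bounds.

Fixing the $i$-th coordinate of a thick set leaves the surviving fibers in the other directions intact. Thus $X'$ is thick. The set $Y'$ is a non-empty union of thick sets obtained in this way, so it is thick too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disp}]
Fix a protocol of cost $C$ for $f\circ g$ and an adversary for $f$. We maintain a node $v$ of the protocol, the set $F$ of unqueried variables, and thick sets $X\subset A^F$ and $Y\subset B^F$. Each $x\in X$ has a chosen extension $\hat x\in A^n$, and each $y\in Y$ has a chosen extension $\hat y\in B^n$. Every pair $(\hat x,\hat y)$ reaches $v$, and for $i\notin F$ the value $g(\hat x_i,\hat y_i)$ is the adversary's answer.

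We start at the root with $X=A^n$ and $Y=B^n$. The potential $\Phi=-\log\dens(X)-\log\dens(Y)$ starts at $0$ and is never negative. We repeat the following two steps.

\emph{Query step.} Suppose that $AvgDeg_i(Y)<16\tau n|B|$ for some $i\in F$. Then $\dens(Y_{F\setminus\{i\}})>\dens(Y)/(16\tau n)$. Query $z_i$, and apply Lemma \ref{lem:step} with $\beta$ equal to the answer. Replace $X,Y$ by $X',Y'$, where each new element inherits the extension of an element that witnesses its membership. The potential drops by at least $\log(1/(64\tau n))$. If instead $AvgDeg_i(X)<16\tau n|A|$, proceed symmetrically.

\emph{Communication step.} Suppose that no query step applies and that $v$ is not a leaf. Say Alice speaks at $v$. Split $X$ according to the bit she sends on $\hat x$, keep the larger part, and move to the corresponding child. All average degrees of this part are at least $8\tau n|A|$. By Lemma \ref{lem:thick} it has a thick subset of at least half its size, and this becomes the new $X$. The potential grows by at most $2$.

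The process ends at a leaf. Take any $z$ consistent with the answers, and apply Lemma \ref{lem:step} to the remaining coordinates one by one, with $\beta=z_i$. This produces a pair of inputs that reaches the leaf and on which the gadgets evaluate to $z$. So the label of the leaf is correct for all such $z$, and at least $D^{dt}(f)$ queries were made. Hence $D^{dt}(f)\cdot\log(1/(64\tau n))\le2C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ramsey}]
We use Erd\H{o}s's counting argument. In a random $2^k\times2^k$ Boolean matrix, the expected number of monochromatic $2k\times2k$ rectangles is
$$2\binom{2^k}{2k}^2\,2^{-4k^2}\le\frac{2}{((2k)!)^2}<1.$$
So there is a $\tau$-disperser with $\tau=2k\cdot2^{-k}$.

Li \cite{Li} constructed a polynomial-time computable one-bit extractor, with any prescribed constant error, for two independent $k$-bit sources of min-entropy $O(\log k)$. With error below $1/2$, it is a $\tau$-disperser for $\tau=k^{O(1)}2^{-k}$. Apply Theorem \ref{thm:disp} in both cases.
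\end{proof}

\section{Online Shattering}\label{sec:online}

Lemmas \ref{lem:pajor} and \ref{lem:tal} together show that a dense subset of the cube shatters a sparse random set $V$, after a few elements are removed from $V$. We need this for a subset of the cube that changes over time, in a way that may depend on $V$. Removed elements are never returned, so we must bound the total number of removals.

Fix an alphabet $\Sigma$ with $|\Sigma|\ge4$, and put $\lambda=\lceil\log(2|\Sigma|)\rceil$. A \emph{view} is a finite sequence of non-empty words over $\Sigma$. Its \emph{length} $|w|$ is its total number of letters. The empty view is denoted by $\Lambda$, and $ww'$ is the concatenation of two sequences. A \emph{prefix} of $w$ is an initial segment of the sequence, possibly $\Lambda$ or $w$ itself. A \emph{child} of $w$ is obtained by appending one word. There are at most $(2|\Sigma|)^j$ views of length $j$, and hence at most $2^{\lambda T}$ views of length less than $T$.

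A \emph{system} on a finite set $U$ assigns a set $Y(w)\subset\{0,1\}^U$ to every view $w$. It is \emph{full} if $Y(\Lambda)=\{0,1\}^U$. A \emph{budget} assigns a non-negative integer $\kappa(w)$ to every view $w$.

\begin{definition}\label{def:safe}
A set $V\subset U$ is \emph{$(T,\kappa)$-safe} for a system $Y$ if one can choose, for all views $w$ with $|w|<T$, sets $Z(w)\subset Y(w)$ and $P(w)\subset U$ with $|P(w)|\le\kappa(w)$ so that:
\begin{enumerate}[label=(\alph*)]
\item $Z(\Lambda)\ne\varnothing$;
\item if $w^+$ is a child of $w$, $|w^+|<T$, and $Z(w)\cap Y(w^+)\ne\varnothing$, then $Z(w^+)\ne\varnothing$;
\item if $Z(w)\neq\varnothing$, then $Z(w)$ shatters $V\setminus\bigcup_{w'}P(w')$, where $w'$ ranges over the prefixes of $w$.
\end{enumerate}
\end{definition}

One should think of $Z(w)$ as the tables that a player keeps available, and of $P(w)$ as the positions given up on arriving at $w$. The safe sets form a down-set.

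\begin{lemma}[Online shattering]\label{lem:online}
For all integers $b\ge2$ and $h\ge0$ there is a budget $\kappa$, depending only on $\Sigma,b,h$, with the following properties.
\begin{enumerate}
\item $\kappa(\Lambda)=0$, and if $|w|<b^h$, then the sum of $\kappa$ over the prefixes of $w$ is at most $5\lambda hb^{h+1}$.
\item For every full system on any finite set $U$, a $4^{-h}$-random subset of $U$ is $(b^h,\kappa)$-safe with probability at least $0.9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_j=2^{\lambda b^j}$ and $\delta_h=\sum_{j=1}^h2/N_j$. Since $\lambda\ge3$ and $b\ge2$, we have $\delta_h<0.1$. We prove the lemma by induction on $h$, with failure probability at most $\delta_h$.

For $h=0$ only the view $\Lambda$ matters. Take $\kappa=0$ and $Z(\Lambda)=\{0,1\}^U$.

Now let $h\ge1$, and let $\kappa'$ be the budget for $h-1$. Put
$$T=b^h,\qquad T'=b^{h-1},\qquad N=N_h,\qquad t=5\lambda T,\qquad\rho=4^{-h}.$$
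There are at most $N$ views of length less than $T$, and $2^t=N^5$.

\emph{Checkpoints and the budget.} Declare $\Lambda$ to be a checkpoint. Declare a non-empty view $w$ to be a checkpoint if $|w|-|c|\ge T'$, where $c$ is the last checkpoint among the proper prefixes of $w$. Every view then has a unique representation $cw'$ in which $c$ is a checkpoint and $|w'|<T'$, and $c$ is its last checkpoint. Define
$$\kappa(cw')=\begin{cases}t&\text{if $w'=\Lambda$ and $c\ne\Lambda$,}\\ \kappa'(w')&\text{otherwise.}\end{cases}$$
A view of length less than $T$ has at most $b$ checkpoints among its prefixes. Group its prefixes by their last checkpoint. Each group contributes at most $t+5\lambda(h-1)b^h=5\lambda hb^h$ to the sum of $\kappa$. This proves the first property.

\emph{Removing small sets.} Let $Y$ be a full system. Start with $Y^*=\{0,1\}^U$. While some view $w$ with $|w|<T$ satisfies $0<\dens(Y^*\cap Y(w))<N^{-2}$, remove $Y(w)$ from $Y^*$. Each view is used at most once. So in the end $\dens(Y^*)\ge1-1/N$, and each of the sets $Y^*\cap Y(w)$ with $|w|<T$ is empty or has density at least $N^{-2}$. The set $Y^*$ does not depend on any random choice.

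Call a checkpoint $c$ \emph{live} if $|c|<T$ and $Y^*\cap Y(c)\ne\varnothing$. For such $c$, consider the system $Y_c(w')=Y^*\cap Y(cw')$. Let $\mathcal G_c$ be the down-set of all sets that are $(T',\kappa')$-safe for $Y_c$.

\emph{The down-sets $\mathcal G_c$ are large.} We claim that
\begin{equation}\label{eq:large}
\mu_{2\rho}(\mathcal G_c)\ge(1-\delta_{h-1})\cdot\dens(Y_c(\Lambda)).
\end{equation}
Choose $W\subset U$ uniformly, and let $V_0$ be a $4^{-(h-1)}$-random subset of $W$. Then $V_0$ is a $2\rho$-random subset of $U$. By Lemma \ref{lem:pajor}, $W$ is shattered by $Y_c(\Lambda)$ with probability at least $\dens(Y_c(\Lambda))$.

Fix such a $W$, and fix a map $\sigma:\{0,1\}^W\to Y_c(\Lambda)$ that sends every string to an extension of it. The sets $\sigma^{-1}(Y_c(w'))$ form a full system on $W$. By induction, $V_0$ is $(T',\kappa')$-safe for this system with probability at least $1-\delta_{h-1}$.

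If $Z,P$ witness this, then the sets $\sigma(Z(w'))$, with the same $P$, witness $V_0\in\mathcal G_c$. Indeed, (a) is clear. Condition (b) holds because $\sigma(Z(w'))$ meets a set exactly when $Z(w')$ meets its preimage. Condition (c) holds because $\sigma$ preserves the coordinates in $W$. This proves \eqref{eq:large}.

\emph{The random set.} Let $V$ be $\rho$-random. Since $Y_\Lambda(\Lambda)=Y^*$, inequality \eqref{eq:large} gives
$$\Pr[V\in\mathcal G_\Lambda]\ge\mu_{2\rho}(\mathcal G_\Lambda)\ge1-\delta_{h-1}-1/N.$$
For any live $c$, it gives $\mu_{2\rho}(\mathcal G_c)\ge N^{-2}/2$. So Lemma \ref{lem:tal} and Markov's inequality yield
$$\Pr[\dist(V,\mathcal G_c)>t]\le2N^2\cdot2^{-t}\le N^{-2}.$$
Take a union bound over the live checkpoints. With probability at least $1-\delta_{h-1}-2/N=1-\delta_h$, there are sets $R_c$ such that $R_\Lambda=\varnothing$, and $|R_c|\le t$ and $V\setminus R_c\in\mathcal G_c$ for all live $c$. We show that $V$ is then $(T,\kappa)$-safe.

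\emph{The witnesses.} For live $c$, let $Z_c,P_c$ witness $V\setminus R_c\in\mathcal G_c$. Note that $P_c(\Lambda)=\varnothing$, since $\kappa'(\Lambda)=0$. Put
$$Z(cw')=Z_c(w'),\qquad P(c)=R_c,\qquad P(cw')=P_c(w')\ \text{ for }w'\ne\Lambda.$$
If $c$ is not live, put $Z(cw')=P(cw')=\varnothing$.

The size bounds and conditions (a) and (c) follow from the corresponding properties of $Z_c,P_c$. For (b), let $w^+$ be a child of $w=cw'$ with $|w^+|<T$, and suppose that $Z(w)$ meets $Y(w^+)$. Since $Z(w)\subset Y^*$, it also meets $Y^*\cap Y(w^+)$. If $w^+$ is not a checkpoint, then $Z(w^+)\ne\varnothing$ by condition (b) for $Z_c$. If $w^+$ is a checkpoint, then it is live, and $Z(w^+)=Z_{w^+}(\Lambda)\ne\varnothing$ by condition (a).
\end{proof}

\section{The Double Index Gadget}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. Fix an adversary for $f$ and a protocol $\Pi$ of cost $C$ for $f\circ\DI_m$. We may assume $C<D\log m$.

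Let $U=[n]\times[m]$. We call elements of $[n]$ \emph{blocks} and elements of $U$ \emph{positions}. Alice's input is $(p,x)$ and Bob's input is $(q,y)$, where $p,q\in[m]^n$ and $x,y\in\{0,1\}^U$. The gadget in block $i$ evaluates to $y_{i,p_i}\oplus x_{i,q_i}$.

\subsection{Parameters and the choice of pointers}

We use the alphabet $\Sigma=\{0,1\}\cup(U\times\{0,1\})$, so that $\lambda=\lceil\log(4nm+4)\rceil$. A letter from $\{0,1\}$ is a \emph{bit} of the protocol. A letter $(u,\beta)$ is a \emph{fact}, stating that a table has value $\beta$ at position $u$. Put
$$h=\big\lceil\sqrt{\log(C+D+1)}\,\big\rceil,\quad b=2^h,\quad K=5\lambda hb^{h+1},\quad r=\frac{26\lambda K}{D},\quad s=\frac{m}{2\cdot4^h}.$$
Then $b^h>C+D$. Let $\kappa$ be the budget from Lemma \ref{lem:online}. From now on ``safe'' means $(b^h,\kappa)$-safe. We will prove the following.

\begin{proposition}\label{prop:bound}
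$C\ge D\log\dfrac{s}{48r}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} from Proposition \ref{prop:bound}]
Since $(h-1)^2\le\log(C+D+1)$, we have
$$b^{h+1}=2^{h^2+h}\le8^h(C+D+1)\le8^hD(\log m+2).$$
Hence $\log r=O(h+\log\lambda)$, and so $\log(s/(48r))\ge\log m-O(h+\log\lambda)$. Finally, $\log\lambda=O(\log\log(nm))$ and $h=O(\sqrt{\log D}+\log\log(nm))$.
\end{proof}

Proposition \ref{prop:bound} is trivial if $s\le48r$, so assume $s>48r$. Then $r<m$. Also $s>1000\lambda$, because $K\ge D$.

For each $q\in[m]^n$ define a system $Y^q$ on $U$. A table $y$ belongs to $Y^q(w)$ if the following two conditions hold.
\begin{itemize}
\item The table $y$ satisfies all facts in $w$.
\item The bits in $w$ form a path from the root of $\Pi$, and each bit sent by Bob on this path is the one he sends on input $(q,y)$.
\end{itemize}
Define systems $X^p$ for Alice in the same way. All these systems are full.

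Let $V,V'$ be independent $4^{-h}$-random subsets of $U$. Write $V_i=\{j:(i,j)\in V\}$, and define $V'_i$ likewise. Put
$$\mathcal P=\Big\{p\in\prod_iV_i:V'\text{ is safe for }X^p\Big\},\qquad
\mathcal Q=\Big\{q\in\prod_iV'_i:V\text{ is safe for }Y^q\Big\}.$$
By the Chernoff bound, all $V_i$ and $V'_i$ have size at least $s$, except with probability at most $2ne^{-s/4}<0.1$. For fixed $V$, Lemma \ref{lem:online} shows that the expected fraction of $\prod_iV_i$ outside $\mathcal P$ is at most $0.1$. So this fraction exceeds $1/2$ with probability at most $0.2$. The same holds for $\mathcal Q$. We can therefore fix $V,V'$ so that
\begin{equation}\label{eq:pointers}
|V_i|,|V'_i|\ge s\ \text{ for all }i,\qquad|\mathcal P|\ge\frac12\prod_i|V_i|,\qquad|\mathcal Q|\ge\frac12\prod_i|V'_i|.
\end{equation}
For each $p\in\mathcal P$ and each $q\in\mathcal Q$, fix witnesses of safety as in Definition \ref{def:safe}. When we speak of a player's sets $Z(w)$ and $P(w)$, we mean the witnesses for that player's pointer vector.

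\subsection{The experiment}

Draw $p\in\mathcal P$ and $q\in\mathcal Q$ uniformly and independently. The experiment makes a sequence of public announcements, called the \emph{record}. Each announcement is a function of $(p,q)$ and the preceding record. \emph{All probabilities in this subsection are conditional on the current record.} The word ``first'' refers to arbitrary orders fixed in advance.

Initially all blocks are \emph{free}, and during the experiment some become \emph{frozen}. Alice and Bob have views $w_A$ and $w_B$, initially empty. There is also a word $\omega$ over $\Sigma$, initially empty, which collects letters for the player who is currently passive.

Whenever a player's view is extended to a child $w$, that player receives $\kappa(w)$ new \emph{slots}. The slots are filled with the elements of the player's set $P(w)$, padded with blanks. The views and the numbers of slots are determined by the record. The content of a slot is determined by the record and its owner's pointer vector.

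We describe the steps with Bob active and Alice passive. The other case is symmetric. The experiment begins with Step 1.

\begin{enumerate}
\item \emph{Protocol step.} The two views contain the same bits, and these lead to a node of $\Pi$. The player who speaks at this node, say Bob, becomes active. He takes the first $y\in Z(w_B)$ and announces the bit he would send on input $(q,y)$. His view is extended by this bit, and the bit is also appended to $\omega$.

\item \emph{Tests.} While the active player Bob has an untested slot, do the following.
\begin{itemize}
\item \emph{Pointer test.} If $\Pr[p_i=j]>1/r$ for some free block $i$ and some $j$, take the first such pair and announce whether $p_i=j$. If so, freeze block $i$.
\item \emph{Slot test.} Otherwise, test Bob's first untested slot. If it contains a position $(i,p_i)$ with $i$ free, announce this position and freeze block $i$. We call this outcome a \emph{hit}. If it does not, announce ``miss''.
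\end{itemize}
Block $i$ is \emph{frozen} as follows. The value $p_i$ is already public, and $q_i$ is now announced. Bob takes the first $y\in Z(w_B)$ and announces $\beta=y_{i,p_i}$. His view is extended by the fact $((i,p_i),\beta)$. We query $z_i$ from the adversary and append the fact $((i,q_i),\beta\oplus z_i)$ to $\omega$.

\item \emph{Handover.} If $\omega$ is empty, go to Step 1. Otherwise extend the passive player's view by the single word $\omega$, make $\omega$ empty, exchange the active and passive roles, and go to Step 2.
\end{enumerate}

The experiment stops as soon as the freezing of the $D$-th block is complete.

Each view contains at most $C$ bits and at most $D$ facts. So its length stays below $b^h$, and each player receives at most $K$ slots in total. A failed pointer test rules out one value of one pointer forever. Hence the number of steps is bounded.

\begin{lemma}\label{lem:run}
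Throughout the experiment, Alice's set $Z(w_A)$ and Bob's set $Z(w_B)$ are non-empty, and Step 1 is never entered at a leaf of $\Pi$. Consequently, the experiment always ends with exactly $D$ frozen blocks.
\end{lemma}

\begin{proof}
We begin with an observation.
\begin{quote}
$(*)$ If Bob has no untested slots and $Z(w_B)\ne\varnothing$, then $Z(w_B)$ shatters $\{(i,p_i):i\text{ is free}\}$. The same holds for Alice and the positions $(i,q_i)$.
\end{quote}
Indeed, these positions lie in $V$. Suppose that one of them belonged to $P(w')$ for a prefix $w'$ of $w_B$. Since $\kappa(\Lambda)=0$, we have $w'\ne\Lambda$, so the position was placed in a slot. Testing that slot would have frozen its block. Now $(*)$ follows from condition (c).

The two sets are non-empty at the start by (a). When the active player's view is extended, the table that the player has just taken satisfies the new letter. So (b) applies.

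Consider next a handover to Alice. When she last became passive, she had no untested slots, and her view has not changed since. The word $\omega$ consists of at most one bit, sent by Bob, and of facts about positions $(i,q_i)$. These positions lie in distinct blocks, all of which were free at that earlier moment. By $(*)$, some $x\in Z(w_A)$ satisfies all these facts. Bob's bit places no restriction on $x$, so (b) applies again. A handover to Bob is symmetric.

Finally, suppose that Step 1 is entered at a leaf. Then fewer than $D$ variables have been queried, $\omega$ is empty, and nobody has an untested slot. Let $z$ be any string consistent with the answers, and take any $x\in Z(w_A)$. By $(*)$, there is $y\in Z(w_B)$ with $y_{i,p_i}=z_i\oplus x_{i,q_i}$ for all free $i$. For frozen $i$, the same equality follows from the facts in the two views. The inputs $(p,x)$ and $(q,y)$ reach the leaf, and the gadgets evaluate to $z$ on them. So the label of the leaf is correct for every such $z$. This contradicts the choice of the adversary.
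\end{proof}

\subsection{Counting the frozen blocks}

Let $\xi$ be the number of blocks frozen by pointer tests, and let $\eta$ be the number of hits. By Lemma \ref{lem:run}, $\xi+\eta=D$.

\begin{lemma}\label{lem:hits}
$\E\eta\le6K/r$.
\end{lemma}

\begin{proof}
In this proof information is measured in nats. We follow the mutual information between $p$ and $q$ under their distribution given the current record. It starts at $0$ and is never negative.

Fix a record, and let $O$ be the next announcement. Since $O$ is a function of $(p,q)$, the chain rule shows that the expected change of the mutual information is
$$I(p;q\mid O)-I(p;q)=H(O\mid q)-I(p;O).$$
This is at most $0$ if $O$ is a function of $q$ alone. By symmetry, the same is true if $O$ is a function of $p$ alone. These two cases cover all announcements except the outcomes of slot tests.

Consider a test of one of Bob's slots, and let $\pi$ be the probability of a hit. The content of the slot is a function of $q$. So, given $q$, the outcome is determined by whether a hit occurs. Hence
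$$H(O\mid q)\le\pi\ln(e/\pi).$$
An outcome $O=(i,j)$ implies $p_i=j$. This event has probability at most $1/r$, since otherwise a pointer test would have been made. So the distribution of $p$ given such an outcome has Kullback--Leibler divergence at least $\ln r$ from the distribution of $p$. Averaging over the outcomes gives
$$I(p;O)\ge\pi\ln r.$$
Using $\ln t\le t/e$, we see that the expected change is at most
$$\pi\ln\frac{e}{\pi r}=\pi\ln\frac{e^2}{\pi r}-\pi\le\frac er-\pi.$$
This bound also holds when $\pi=0$, and it holds for Alice's slots by symmetry.

There are at most $2K$ slot tests, and the expected sum of their hit probabilities is $\E\eta$. Summing over the experiment, we get $0\le2eK/r-\E\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $R$ be the final record. We estimate its entropy, in bits, from both sides. Put $\ell_i=\log|V_i|+\log|V'_i|$ and $L=\log(s/(6r))$.

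By \eqref{eq:pointers}, $H(p,q)\ge\sum_i\ell_i-2$. The record is a function of $(p,q)$, and it determines both pointers of every frozen block. Therefore
\begin{equation}\label{eq:lower}
H(R)=H(p,q)-H(p,q\mid R)\ge\E\sum_{i\text{ frozen}}\ell_i-2.
\end{equation}

On the other hand, $H(R)$ is the expected sum of the entropies of the announcements, each taken given the record before it. We count each test together with the two announcements of the freezing that may follow it. We describe the case when Bob is active.

\begin{itemize}
\item A protocol step contributes at most $1$. There are at most $C$ of them.

\item A pointer test in block $i$, with success probability $\pi>1/r$, contributes at most
$$\pi\log(e/\pi)+\pi(\log|V'_i|+1)\le\pi\big(\log(6r)+\log|V'_i|\big)\le\pi(\ell_i-L).$$
The last step uses $|V_i|\ge s$.

\item A slot test with hit probability $\pi$ contributes at most
$$\pi\log(e/\pi)+\pi\big(\log(nm)+\log m+1\big)\le\frac1r+\pi\log(2ernm^2)\le\frac1r+3\lambda\pi.$$
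Here we used $\pi\log(1/(\pi r))\le1/r$ and $r<m$. There are at most $2K$ slot tests.
\end{itemize}
Let $S$ be the set of blocks frozen by pointer tests, so that $|S|=\xi$. Adding up the contributions gives
\begin{equation}\label{eq:upper}
H(R)\le C+\E\sum_{i\in S}(\ell_i-L)+\frac{2K}r+3\lambda\,\E\eta.
\end{equation}
Since all $\ell_i$ are non-negative, \eqref{eq:lower} and \eqref{eq:upper} imply
$$L\cdot\E\xi\le C+2+\frac{2K}r+3\lambda\,\E\eta.$$
Now substitute $\xi=D-\eta$, and use $L\le\lambda$ and Lemma \ref{lem:hits}:
$$LD\le C+2+\frac{2K}r+4\lambda\,\E\eta\le C+2+\frac{26\lambda K}r=C+2+D\le C+3D.$$
Thus $C\ge D(L-3)=D\log(s/(48r))$.
\end{proof}

The term $\sqrt{\log D}$ in Theorem \ref{thm:main} comes only from Lemma \ref{lem:online}, where the density $4^{-h}$ is balanced against the factor $b$ in the budget. Suppose that the lemma held for views of length less than $T$ with density $(\lambda\log T)^{-O(1)}$ and total budget $T(\lambda\log T)^{O(1)}$. Then the proof above would give a gadget of communication complexity $O(\log\log n)$. We do not know whether this stronger lemma is true.

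\appendix

\section{Proof of Lemma \ref{lem:thick}}

While the current set has a fiber of size less than $d/(2n)$, delete all points of that fiber. Each pair $(i,x')$ with $x'\in X_{F\setminus\{i\}}$ is used at most once, and there are at most $n|X|/d$ such pairs. So at most $|X|/2$ points are deleted. \qed

\section{Proof of Lemma \ref{lem:pajor}}

We show by induction on $|U|$ that $Y$ shatters at least $|Y|$ sets. This is clear for $U=\varnothing$. Otherwise fix $u\in U$, and let $Y_0,Y_1\subset\{0,1\}^{U\setminus\{u\}}$ be the two slices of $Y$ along $u$. A set $W$ shattered by either slice is shattered by $Y$. If $W$ is shattered by both, then $Y$ also shatters $W\cup\{u\}$. Hence $Y$ shatters at least $|Y_0|+|Y_1|=|Y|$ sets. \qed

\section{Proof of Lemma \ref{lem:tal}}

We use induction on $|U|$, the case $U=\varnothing$ being clear. Fix $u\in U$. Among the subsets $G$ of $U\setminus\{u\}$, let $\mathcal G_0$ consist of those with $G\in\mathcal G$, and let $\mathcal G_1$ consist of those with $G\cup\{u\}\in\mathcal G$. These are down-sets, and $\mathcal G_1\subset\mathcal G_0$. Write $\mu_{2\rho}(\mathcal G_0)=a>0$ and $\mu_{2\rho}(\mathcal G_1)=\theta a$, where $0\le\theta\le1$. Then
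$$\mu_{2\rho}(\mathcal G)=a\big(1-2\rho(1-\theta)\big).$$

Let $V_0=V\setminus\{u\}$. If $u\notin V$, then $\dist(V,\mathcal G)=\dist(V_0,\mathcal G_0)$. If $u\in V$, then $\dist(V,\mathcal G)$ is at most $1+\dist(V_0,\mathcal G_0)$. When $\theta>0$, it is also at most $\dist(V_0,\mathcal G_1)$. By induction, with the convention $1/0=\infty$,
$$\E\,2^{\dist(V,\mathcal G)}\le\frac{1-\rho+\rho\min(2,1/\theta)}{a}\le\frac{1+2\rho(1-\theta)}{a}\le\frac1{\mu_{2\rho}(\mathcal G)}.$$
The middle step uses $\min(2,1/\theta)\le1+2(1-\theta)$, which is checked separately for $\theta\le1/2$ and $\theta\ge1/2$. \qed

\end{document}
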